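\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand*{\C}{\mathbb C}
\newcommand*{\Z}{\mathbb Z}
\newcommand*{\Q}{\mathbb Q}
\newcommand*{\R}{\mathbb R}
\newcommand*{\N}{\mathbb N}
\newcommand*{\KK}{\mathrm{KK}}
\newcommand*{\RKK}{\mathrm{RKK}}
\newcommand*{\K}{\mathrm{K}}
\newcommand*{\KX}{\mathrm{KX}}
\newcommand*{\KC}{\mathrm{KC}}
\newcommand*{\Hc}{\mathrm{H}_{\mathrm c}}
\newcommand*{\ADir}{\mathsf{P}}
\newcommand*{\Dirac}{\mathsf{D}}
\newcommand*{\EG}{{\mathcal{E}G}}
\newcommand*{\CI}{\langle\mathcal{CI}\rangle}
\newcommand*{\Hilm}{\mathcal{E}}
\newcommand*{\Hils}{\mathcal{H}}
\newcommand*{\HH}{\mathbb{H}}
\newcommand*{\Alg}{\mathcal{A}}
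\newcommand*{\Sus}{\mathcal{S}}
\newcommand*{\Conc}{\mathcal{C}}
\newcommand*{\Rips}{\mathcal{R}}
\newcommand*{\Ball}{\mathrm{B}}
\newcommand*{\Thom}{\mathbf{F}}
\newcommand*{\bvr}{\mathfrak{c}^{\mathfrak{red}}}
\newcommand*{\abs}[1]{\lvert#1\rvert}
\newcommand*{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{The scope of descent for the Dirac dual Dirac method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a locally compact group of finite rational dimension. We prove that $G$ has a dual Dirac morphism if and only if its ordinary coarse co-assembly map is a rational isomorphism. No coefficients and no equivariance are needed, and torsion is unrestricted. The criterion fails for a torsion free group of type $F_\infty$, and surjectivity alone is insufficient even for closed aspherical manifolds. For every locally compact group, we determine the range of the co-assembly map and the ideal of regularising classes in terms of concentrated probability measures.
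\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a second countable locally compact group and let $\abs{G}$ be the underlying coarse space. Heath Emerson and Ralf Meyer \cite{EM,EM2} introduced the \emph{coarse co-assembly map}
\begin{equation}\label{eq:mu}
\mu^*_{\abs{G}}\colon \K_{*+1}\bigl(\bvr(\abs{G})\bigr)\to\KX^*(\abs{G})
\end{equation}
from the $\K$-theory of the reduced stable Higson corona to coarse $\K$-theory. It is invertible whenever $G$ has a dual Dirac morphism in the sense of \cite{MN}. The \emph{Descent Principle} of \cite{EM} gives the converse for discrete groups with finite $BG$.

In the other cases that it covers, it requires more than \eqref{eq:mu}; see \cite[Theorems 35 and 41]{EM}. For a torsion free discrete group with finite dimensional $BG$, it uses coefficients in $C_0(\N)$. For a locally compact group with a $G$-compact universal proper space $\EG$, it uses the $H$-equivariant maps for all smooth compact subgroups $H$, which involve more than the coarse space $\abs{G}$. For a discrete group with finite dimensional $\EG$, it uses both, and assumes that there are finitely many conjugacy classes of finite subgroups. The purpose of this article is to find out how far \eqref{eq:mu} alone controls the Dirac dual Dirac method.

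We say that $G$ has \emph{finite rational dimension} if its group of components has finite rational cohomological dimension (Definition~\ref{def:dim}). All the groups just mentioned have this property. Our main result, Theorem~\ref{the:descent}, is that \emph{a group of finite rational dimension has a dual Dirac morphism if and only if \eqref{eq:mu} is an isomorphism after tensoring with $\Q$}. This removes the coefficients, the equivariance and the restrictions on torsion, allows $\EG$ to be infinite dimensional, and weakens isomorphism to rational isomorphism.

One would like to drop the hypothesis on $G$ as well. This is impossible. We exhibit a torsion free group of type $F_\infty$ without a dual Dirac morphism whose co-assembly map is invertible for all coefficients (Theorem~\ref{the:infinite}). Nor can isomorphism be weakened to surjectivity: there is a closed aspherical manifold whose fundamental group has a surjective co-assembly map but no dual Dirac morphism (Theorem~\ref{the:surjective}).

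The proofs rest on a result that holds for all $G$ and applies to individual classes. Let $\Conc_n$ be the space of probability measures on $G$ for which each coarsely $1$-Lipschitz map to Hilbert space has mean deviation at most $n$. These spaces define a $\K$-theory group $\KC^*_G(B)$. For each proper $G$-$C^*$-algebra $B$ we factorise
\begin{equation}\label{eq:p}
p_\EG^*\colon \KK^G_*(\C,B)\to\RKK^G_*(\EG;\C,B)
\end{equation}
as a \emph{surjection} onto $\KC^*_G(B)$ followed by a restriction map (Theorem~\ref{the:factor}). For $B=C_0(G)$, this describes the range of \eqref{eq:mu} topologically. It also identifies the \emph{regularising classes}, which are shown in \cite{EM} to give homotopy invariant higher signatures (Theorem~\ref{the:regularising}). Applied to the unit class, it shows that dual Dirac morphisms pass along coarse embeddings between arbitrary locally compact groups.

Several ideas are borrowed. The spaces $\Conc_n$ are modelled on Mikhail Gromov's observable diameter \cite{Gromov}; compare the Poincar\'e inequalities in \cite{Tessera}. Our averaging of cycles is related to the observation in \cite{EM2} that the Kazhdan projection of an expander pairs trivially with classes from the corona. The cycles that we construct are Lipschitz vector fields in the tradition of \cite{Kasparov,CGM}. As in \cite{KS}, they live near a space of measures, and we use the algebra of Nigel Higson, Gennadi Kasparov and Jody Trout \cite{HKT,HK} to handle infinite dimensions. Jean-Louis Tu \cite{Tu} constructed $\gamma$-elements for discrete groups that embed coarsely in Hilbert space, and surjectivity results for co-assembly under combability hypotheses appear in \cite{EW}. A group with non-injective reduced Baum-Connes assembly map, and hence without a dual Dirac morphism, is announced in \cite{OpenAI}; we do not use it.

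Two questions remain open here. We do not know whether injectivity of \eqref{eq:mu} alone suffices for groups of finite rational dimension, and we do not determine the kernel of the surjection onto $\KC^*_G(B)$.

\section{Dirac morphisms, co-assembly, and concentrated measures}

Throughout, groups and $\EG$ are locally compact and second countable, and coefficient algebras are separable. Groups act on the left and carry the left invariant coarse structure; inversion translates this into the convention of \cite{EM}. The identity of $G$ is $e$.

\subsection{Results that we use}

A morphism in $\KK^G$ is a \emph{weak equivalence} if it is invertible in $\KK^H$ for all compact $H\subseteq G$. Let $\CI$ be the localising subcategory generated by the algebras induced from compact subgroups. A \emph{Dirac morphism} is a weak equivalence $\Dirac\in\KK^G(\ADir,\C)$ with $\ADir\in\CI$. A \emph{dual Dirac morphism} is an $\eta\in\KK^G(\C,\ADir)$ with $\eta\circ\Dirac=1$. We need the following facts.
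\begin{enumerate}[(A)]
\item Dirac morphisms exist, and proper algebras belong to $\CI$. For $A\in\CI$, the functor $\KK^G(A,-)$ inverts weak equivalences. Hence weak equivalences between objects of $\CI$ are invertible \cite[Propositions 4.4, 4.6, Corollary 7.3]{MN}.
\item The map \eqref{eq:p} is naturally equivalent to $\Dirac^*\colon\KK^G_*(\C,B)\to\KK^G_*(\ADir,B)$. It is invertible if $B\in\CI$ and $G$ has a dual Dirac morphism \cite[Theorems 7.1, 8.3]{MN}.
\item For a compact subgroup $H$ and an $H$-$C^*$-algebra $D$, the $H$-equivariant co-assembly map $\mu^*_{\abs{G},H,D}$ with coefficients $D$ is equivalent to \eqref{eq:p} for $B=\Ind_H^GD$. In particular, \eqref{eq:mu} is the case $B=C_0(G)$ \cite[Theorem 16]{EM}.
\item If $(X_n)$ exhausts $\EG$ by closed $G$-compact subsets, then $\RKK^G_*(\EG;\C,B)\cong\K_*(\varprojlim C_0(X_n,B)\rtimes G)$ \cite[Lemma 20]{EM}.
\item The $\K$-theory of $\sigma$-$C^*$-algebras has six term exact sequences. For a tower of surjections it has the Milnor sequence \cite{Phillips}
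\[
0\to\varprojlim\nolimits^1\K_{*+1}(A_n)\to\K_*(\varprojlim A_n)\to\varprojlim\K_*(A_n)\to0.
\]
\end{enumerate}
Following \cite{EM}, we call a class in $\RKK^G_*(\EG;\C,\C)$ \emph{regularising} if it has the form $p_\EG^*(\Dirac\circ\alpha)$ with $\alpha\in\KK^G_*(\C,\ADir)$. By (A) and (B), the class $1$ is regularising if and only if $G$ has a dual Dirac morphism.

\subsection{Concentrated measures}

Fix a proper left invariant metric $d$ that induces the topology of $G$, and write $\Ball(y,R)$ for its closed balls. Let $M$ be the compact convex space of probability measures on the one-point compactification $G^+$. A \emph{test function} is a continuous, compactly supported map $\phi$ from $G$ to a separable real Hilbert space with
\[
\abs{\phi(x)-\phi(y)}\le d(x,y)+1\qquad\text{for all $x,y\in G$.}
\]
We put $\phi(\infty)=0$ and $\phi(\lambda)=\int\phi\,d\lambda$ for $\lambda\in M$.

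\begin{defn}
For $\lambda\in M$ let
\[
w(\lambda)=\sup_\phi\int_{G^+}\abs{\phi(x)-\phi(\lambda)}\,d\lambda(x),
\]
where $\phi$ runs through the test functions. For $n\ge1$, let $\Conc_n$ be the set of $\lambda\neq\delta_\infty$ with $w(\lambda)\le n$. Let $\Conc=\bigcup\Conc_n$.
\end{defn}

The function $w$ is $G$-invariant and lower semicontinuous. So $\Conc_n\cup\{\delta_\infty\}$ is compact, and $\Conc_n$ is locally compact and closed in $\Conc_{n+1}$.

\begin{lemma}\label{lem:conc}
Let $\lambda\in\Conc_n$.
\begin{enumerate}[(1)]
\item We have $\lambda(G)=1$.
\item If $\phi$ is a bounded continuous map from $G$ to a Hilbert space with $\abs{\phi(x)-\phi(y)}\le c\,(d(x,y)+1)$, then $\int\abs{\phi-\phi(\lambda)}\,d\lambda\le cn$.
\item A subset of $\Conc_n$ is relatively compact if and only if $\int d(x,e)\,d\lambda(x)$ is bounded on it. The action of $G$ on $\Conc_n$ is proper, and $\lambda\to\infty$ in $\Conc_n/G$ if and only if $\sup_y\lambda(\Ball(y,R))\to0$ for every $R$.
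\item Let $\kappa$ be a probability measure on $\Ball(e,1)$. Any probability measure $\lambda'\le2(\lambda+\lambda*\kappa)$ belongs to $\Conc_{8n+8}$. If $\lambda'$ is confined to a $G$-compact subset of $\Conc_{8n+8}$, then $\lambda$ is confined to a $G$-compact subset of $\Conc_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\phi(x)=\max(0,R-d(x,e))$ we have $\lambda(\{\infty\})\,\phi(\lambda)\le n$, and $\phi(\lambda)\to\infty$ as $R\to\infty$. This gives (1). For (2), multiply $\phi$ by $\max(0,1-d(x,e)/R)$ and let $R\to\infty$.

A subset of $\Conc_n$ is relatively compact if and only if it stays away from $\delta_\infty$. This means that $\lambda(\Ball(e,R))\ge\varepsilon$ on it for some $R$ and $\varepsilon>0$. In that case, (2) applied to the truncations of $d(\cdot,e)$ gives $\int d(x,e)\,d\lambda\le R+n/\varepsilon$. The converse is Markov's inequality. If the first moments of $\lambda$ and $g\lambda$ are at most $c$, then $d(g,e)\le2c$. This proves (3).

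In (4), each test function satisfies $\int\abs{\phi-\phi(\lambda)}\,d\lambda'\le4n+4$. Moreover, $\lambda'(\Ball(y,R))\le4\lambda(\Ball(y,R+1))$, so (3) applies.
\end{proof}

When $w(\lambda)$ is large, a single test function keeps the mean away from \emph{every} value.

\begin{lemma}\label{lem:cone}
For $\lambda\in M$ we have $\sup_\phi\inf_{x\in G^+}\abs{\phi(x)-\phi(\lambda)}\ge w(\lambda)/3$.
\end{lemma}

\begin{proof}
Let $\phi$ be a test function and $I=\int\abs{\phi-\phi(\lambda)}\,d\lambda$. Then
\[
\phi'=\tfrac12\bigl(\phi,\ \abs{\phi-\phi(\lambda)}-\abs{\phi(\lambda)}\bigr)
\]
is a test function. With $s=\abs{\phi(x)-\phi(\lambda)}$ we get $4\abs{\phi'(x)-\phi'(\lambda)}^2=s^2+(s-I)^2\ge I^2/2$.
\end{proof}

Let $\Rips_n$ be the set of probability measures on $G$ with $\iint(d(x,y)+1)\,d\lambda\,d\lambda\le n$. It is a closed subset of $\Conc_n$. By Lemma~\ref{lem:conc}(3), it is $G$-compact, and every $G$-compact subset of $\Conc_n$ lies in some $\Rips_m$. In particular, $\Conc=\bigcup\Rips_n$.

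\subsection{The K-theory of concentrated measures}

For a $G$-$C^*$-algebra $B$, let
\[
\KC^*_G(B)=\K_*\bigl(\varprojlim C_0(\Conc_n,B)\rtimes G\bigr).
\]
Since the actions are proper, Hilbert modules over the crossed products correspond to equivariant Hilbert modules, as in the proof of (D) in \cite{EM}. This gives the following picture.

A \emph{cycle} consists of a countably generated $G$-equivariant Hilbert $B$-module $\Hilm$ and an equivariant family $(F_\lambda)_{\lambda\in\Conc}$ of self-adjoint contractions on $\Hilm$. In even degree, $\Hilm$ is graded and $F_\lambda$ is odd. On each $\Conc_n$, the family must be strictly continuous, and $1-F_\lambda^2$ must be a norm continuous family of compact operators whose norm vanishes at infinity on $\Conc_n/G$. Every cycle defines a class in $\KC^*_G(B)$, and every class arises in this way. The class is unchanged by homotopies, and by perturbations with the properties just required of $1-F_\lambda^2$.

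Choose a cut-off function $c$ on $\EG$ and put $\sigma(y)=c(x^{-1}y)\,dx$. This map $\sigma\colon\EG\to\Conc$ is equivariant and sends each $G$-compact subset continuously into some $\Rips_n$. Pulling back cycles gives
\[
\sigma^*\colon\KC^*_G(B)\to\RKK^G_*(\EG;\C,B).
\]

\begin{lemma}\label{lem:sigma}
The map $\sigma^*$ is equivalent to the restriction map from $\KC^*_G(B)$ to $\K_*(\varprojlim C_0(\Rips_n,B)\rtimes G)$.
\end{lemma}

\begin{proof}
Each $\Rips_n$ maps equivariantly to a $G$-compact subset of $\EG$. The composites with $\sigma$ become equivariantly homotopic to inclusions at a later stage. In $\EG$ this follows from the universal property, and in $\Conc$ we use linear homotopies. So $\sigma$ induces a pro-isomorphism between the towers of $\K$-groups for $(\Rips_n)$ and $(X_n)$. Now apply (D) and (E).
\end{proof}

\section{Concentrated measures and equivariant Kasparov theory}

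This section is devoted to the following theorem, in which $G$ is arbitrary.

\begin{thm}\label{the:factor}
For every proper $G$-$C^*$-algebra $B$ there is a surjective homomorphism $\Psi\colon\KK^G_*(\C,B)\to\KC^*_G(B)$ with $\sigma^*\circ\Psi=p_\EG^*$. In particular, the range of $\mu^*_{\abs{G}}$ corresponds to the range of the restriction map
\begin{equation}\label{eq:res}
\K_*\bigl(\varprojlim C_0(\Conc_n)\bigr)\to\K_*\bigl(\varprojlim C_0(\Rips_n)\bigr).
\end{equation}
\end{thm}

Let $\Sus=C_0(\R)$. We identify the groups of degree $0$ and $1$ for $B$ with those of degree $1$ for $B\otimes\Sus$ and $B\otimes\Sus\otimes\Sus$, respectively. So it suffices to define $\Psi$ in degree $1$ and to prove surjectivity for suspensions. We first define $\Psi$ by averaging and then construct preimages from vector fields.

\subsection{Averaging Kasparov cycles}

Let $B$ be proper over the space $Y$. Let $(\Hilm,F)$ be a cycle for $\KK^G_1(\C,B)$, where $\C$ acts unitally and $F$ is a self-adjoint contraction. Write $xF$ for the translate of $F$ by $x\in G$, and put $F_\lambda=\int xF\,d\lambda(x)$.

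\begin{lemma}\label{lem:average}
The family $(F_\lambda)$ is a cycle for $\KC^1_G(B)$. This defines a homomorphism $\Psi$ with $\sigma^*\circ\Psi=p_\EG^*$. It is natural for equivariant $*$-homomorphisms between proper algebras.
\end{lemma}

\begin{proof}
The family is equivariant and norm continuous on $\Conc_n$, and $F_\lambda-F$ is compact. We must show that $\norm{1-F_\lambda^2}\to0$ as $\lambda\to\infty$ in $\Conc_n/G$.

Fix $0<\varepsilon<1$. There is a compact set $L\subseteq Y$ outside which the fibres of $1-F^2$, and of $gF-F$ for $d(g,e)\le2/\varepsilon$, have norm at most $\varepsilon$. By properness, there is $R$ such that for each $y\in Y$ the set $\{x: x^{-1}y\in L\}$ lies in some ball $\Ball(x_0,R)$.

Localise $\Hilm$ in an irreducible representation of $B$ that lies over $y$. Let $\xi$ be a unit vector in the resulting Hilbert space, and put $f(x)=(xF)\xi$. For $x\notin\Ball(x_0,R)$ and all $x'\in G$ we have
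\[
\abs{f(x)}\ge1-\varepsilon,\qquad\abs{f(x)-f(x')}\le\varepsilon\,(d(x,x')+1).
\]
Let $\psi(x)=\min\bigl(1,\varepsilon\dist(x,\Ball(x_0,R))\bigr)$. Lemma~\ref{lem:conc}(2) applies to $\psi f$ with $c=2\varepsilon$. With $s=\lambda(\Ball(x_0,R+1/\varepsilon))$ we obtain
\[
\abs{F_\lambda\xi}\ge\Bigl|\int\psi f\,d\lambda\Bigr|-s\ge\int\abs{\psi f}\,d\lambda-2\varepsilon n-s\ge1-(2n+1)\varepsilon-2s.
\]
By Lemma~\ref{lem:conc}(3), $s\to0$ uniformly in $x_0$. Since $\varepsilon$ is arbitrary, the claim follows.

The same construction over $C([0,1],B)$ gives homotopy invariance. Additivity and naturality are clear from the formula. Finally, $(F_{\sigma(y)})_{y\in\EG}$ is a compact perturbation of the constant family $F$.
\end{proof}

\subsection{The algebra of a Hilbert space}

Let $\Hils=L^2(G,\R)$ with the left regular representation. Write points of $\HH=\Hils\times[0,\infty)$ as $z=(h,t)$, and identify $\Hils$ with $\Hils\times\{0\}$. Give $\HH$ the weakest topology in which $\abs{z}^2=\abs{h}^2+t^2$ and all the functions $\langle h,u\rangle$ with $u\in\Hils$ are continuous. It is locally compact and second countable.

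We recall the algebra $\Alg$ of \cite{HKT,HK}. It is the inductive limit of the graded tensor products $\Sus\mathbin{\hat\otimes}C_0(E,\operatorname{Cliff}E)$ over the finite dimensional subspaces $E\subseteq\Hils$. We then forget its grading. It is a nuclear $G$-$C^*$-algebra whose centre contains $C_0(\HH)$ as a non-degenerate subalgebra.

By a \emph{vector field} on an open subset of $\HH$ we mean a map $V(z)=s(z)z+\xi(z)\in\Hils\oplus\R$, where $s$ is a continuous real function and $\xi$ is a norm continuous map to $\Hils$. Clifford multiplication $\cl(V)$ is a locally bounded self-adjoint multiplier of $\Alg$ over this subset. It is linear and equivariant in $V$, and $\cl(V)^2=\abs{V}^2$.

The Bott homomorphism $\beta\colon\Sus\to\Alg$, $f\mapsto f(\cl(z))$, is equivariant. By the periodicity theorem of \cite{HKT,HK}, it is a weak equivalence. Only compact groups matter here; for them $\Hils$ is exhausted by finite dimensional invariant subspaces, and $\Alg$ is the homotopy colimit of the corresponding nuclear subalgebras. Let $b\in\KK^G_1(\C,\Alg)$ be the image under $\beta$ of the generator of $\K_1(\Sus)$. By (A) and (E), the product with $b$ is an isomorphism
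\[
b_*\colon\KC^*_G(B)\to\KC^{*+1}_G(B\otimes\Alg)
\]
for every $B$.

Choose $v\ge0$ in $C_c(G)$ with support in $\Ball(e,1/2)$, and let $v_x$ be its left translates. Scale $v$ so that $\kappa(x)=\langle v,v_x\rangle$ has integral $1$. Put $v_\infty=0$ and $v_\lambda=\int v_x\,d\lambda(x)$. The map $\lambda\mapsto v_\lambda$ is weakly continuous on $M$, and norm continuous at each $\lambda$ with $\lambda(G)=1$. For $h\in\Hils$ let $\hat h(x)=\langle h,v_x\rangle$. If $h=v_\lambda$, then $\hat h$ is the density of $\lambda|_G*\kappa$. The set
\[
O=\Bigl\{z\in\HH: t<\abs{h},\ \int\abs{\hat h(x)}\,dx>\tfrac12\Bigr\}
\]
is open and invariant. It contains $v_\lambda$ whenever $\lambda(G)=1$.

The action on $O$ is proper. Otherwise there are $z_j\to z$ and $g_jz_j\to z'$ in $O$ with $g_j\to\infty$. Then $\abs{z}=\abs{z'}$, and $h$ and $g_j^{-1}h'$ are asymptotically orthogonal. Pairing $h_j$ with their sum gives $\abs{z}^2\ge\abs{h}^2+\abs{h'}^2$. But both summands exceed $\abs{z}^2/2$.

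Thus $\Alg_O=C_0(O)\Alg$ is a proper $G$-$C^*$-algebra. Let $\iota\colon\Alg_O\to\Alg$ be the inclusion.

\subsection{A Lipschitz family of vector fields}\label{sec:fields}

Call a closed subset of $O$ \emph{thin} if it meets each closed $G$-compact subset in a compact set. Using an invariant partition of unity, we find a continuous $\vartheta_0\colon O\to[0,1]$ with thin support such that the measure $\vartheta_0(x^{-1}z)\abs{\hat h(x)}\,dx$ has mass greater than $1/2$ for all $z\in O$. Let $r(z)$ be the normalisation of this measure. The map $r\colon O\to\Conc$ is equivariant, it sends compact sets continuously into some $\Rips_n$, and
\begin{equation}\label{eq:r}
r(v_\lambda)\le2\,\lambda*\kappa\qquad\text{for $\lambda\in\Conc$.}
\end{equation}

Now let $S_0\subseteq\Conc$ be an invariant set that meets each $\Conc_n$ in a closed $G$-compact set. Put $S=r^{-1}(S_0)$. Let $\Sigma$ be the closure in $O$ of $O\cap\{v_\lambda:\lambda\in M\}$. Both $S$ and $\Sigma$ are closed and invariant.

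\begin{lemma}\label{lem:metric}
There are a continuous invariant function $\nu\colon O\to\R$ that tends to $+\infty$ on $O/G$, an invariant open set $U\supseteq\Sigma\cap S$, and an equivariant, norm continuous family $(k_z)_{z\in O}$ of positive compact operators on $\Hils$, such that
\begin{enumerate}[(1)]
\item $\abs{k_z^{1/2}(v_x-v_y)}\le d(x,y)+5$ for $z\in O$ and $x,y\in G$;
\item $\abs{k_z^{1/2}(h-v_x)}\ge\nu(z)$ for $z=(h,t)\in U$ and $x\in G^+$;
\item $\{z: k_zv\neq0\}$ is contained in a thin set.
\end{enumerate}
\end{lemma}

\begin{proof}
A test function $\phi$ defines a compact operator $T_\phi h=(\int v)^{-1}\int\phi(g)h(g)\,dg$, and $\abs{T_\phi v_x-\phi(x)}\le2$ for all $x$. Put
\[
\omega_\phi(z)=\inf_{x\in G^+}\abs{T_\phi(h-v_x)},\qquad\omega=\sup_\phi\omega_\phi.
\]
Each $\omega_\phi$ is continuous, and $\omega$ is invariant.

We claim that $\omega\to\infty$ on $(\Sigma\cap S)/G$. Let $z\in\Sigma\cap S$ with $\omega(z)\le n$. Write $z=\lim v_{\lambda_j}$, where $\lambda_j\to\lambda$ in $M$. Then $h=v_\lambda\ne0$, and Lemma~\ref{lem:cone} gives $w(\lambda)\le3n+12$. So $\lambda(G)=1$, the convergence is in norm, and $z=v_\lambda$. Since $r(z)\in S_0$, inequality \eqref{eq:r} and Lemma~\ref{lem:conc}(4) confine $\lambda$ to a $G$-compact subset of $\Conc_{3n+12}$. Hence $z$ is confined to a $G$-compact subset of $O$, as claimed.

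We may therefore choose $\nu$ growing so slowly that $\nu<\omega$ on $\Sigma\cap S$. The open sets $\{\omega_\phi>\nu\}$ and $O\setminus(\Sigma\cap S)$ cover $O$. By properness, there are functions $\psi_j\ge0$ in $C_c(O)$, each supported in a member of this cover, such that the saturations of their supports are locally finite and $\sum_j\int\psi_j(g^{-1}z)\,dg=1$.

If $\psi_j$ is supported in a set $\{\omega_\phi>\nu\}$, choose such a $\phi$ and put $T_j=T_\phi$. For the remaining $j$ put $T_j=0$, and let $U$ be the complement of the saturations of their supports. Define
\[
k_z=\sum_j\int_G\psi_j(g^{-1}z)\;gT_j^*T_jg^{-1}\,dg.
\]
The squares of the norms in (1) and (2) are averages of the corresponding squares for the operators $T_jg^{-1}$. This proves (1) and (2). Assertion (3) holds because each $\phi$ has compact support and the sum is locally finite on $O/G$.
\end{proof}

Choose a continuous $\vartheta\colon O\to[0,1]$ with thin support that equals $1$ on the set in (3). Put $\theta(z,x)=\vartheta(x^{-1}z)$ and
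\[
u_\lambda(z)=\int\theta(z,x)\,v_x\,d\lambda(x).
\]
This is norm continuous on $M\times O$. Since $\theta(z,x)=1$ whenever $k_zv_x\ne0$, we have $k_z^{1/2}u_\lambda(z)=k_z^{1/2}v_\lambda$.

Let $A_z=(1+k_z)^{1/2}\oplus1$ on $\Hils\oplus\R$. The set $\{u_\lambda(z):\lambda\in M\}$ is convex and norm compact. It contains a unique point $\bar u(z)$ that minimises $\abs{A_z(z-\bar u(z))}$. By uniqueness and the compactness of $M$, the map $\bar u$ is equivariant and norm continuous.

On the closed set $S\setminus U$ we have $z\notin\Sigma$ and hence $z\ne\bar u(z)$. So there is a continuous invariant $\rho\ge0$ on $O$ with $\rho(z)\abs{z-\bar u(z)}\ge\nu(z)$ on $S\setminus U$. Define vector fields on $O$ by
\[
V_\lambda(z)=A_z\bigl(z-u_\lambda(z)\bigr)+\rho(z)\,A_z\bigl(z-\bar u(z)\bigr).
\]
They are equivariant, jointly continuous on $M\times O$, and affine in $\lambda$. We write $V_x$ for $V_{\delta_x}$.

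By the nearest point property, the two summands have non-negative inner product. Hence
\begin{equation}\label{eq:angle}
\abs{V_\lambda(z)}^2\ge\abs{A_z(z-u_\lambda(z))}^2+\rho(z)^2\abs{z-\bar u(z)}^2.
\end{equation}
With $c=5+2\abs{v}$, Lemma~\ref{lem:metric} and \eqref{eq:angle} now give, for $x,y\in G$,
\begin{gather}
\abs{V_x(z)-V_y(z)}\le c\,(d(x,y)+1),\label{eq:V1}\\
\abs{V_x(z)}\ge\nu(z)\quad\text{if $z\in S$,}\label{eq:V2}\\
V_x(z)=V_\infty(z)\quad\text{if $\theta(z,x)=0$,}\qquad\text{and}\qquad\abs{V_\infty(z)}\ge\abs{z}.\label{eq:V3}
\end{gather}

\subsection{Constructing Kasparov cycles from concentrated measures}

\begin{prop}\label{pro:lift}
Let $B$ be any $G$-$C^*$-algebra and let $a\in\KC^0_G(B)$. There is $\alpha\in\KK^G_1(\C,B\otimes\Alg_O)$ with $\iota_*\Psi(\alpha)=b_*(a)$.
\end{prop}

\begin{proof}
Represent $a$ by a cycle $(\Hilm,F)$ with grading operator $J$. Let $S_0$ be the set where $\norm{1-F_\lambda^2}\ge1/2$. Applying an odd function to $F$, we arrange that $F_\lambda^2=1$ outside $S_0$. Carry out the construction of Section~\ref{sec:fields} for this $S_0$. For a vector field $N$ with $\abs{N}\le1$, put
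\[
F\mathbin{\#}N=F\otimes1+J(1-F^2)^{1/2}\otimes\cl(N).
\]
This operator is self-adjoint, and $1-(F\mathbin{\#}N)^2=(1-F^2)\otimes(1-\abs{N}^2)$.

\emph{The cycle.} Let $\chi_0(z)=\min(1,\abs{z}/2)$ and $N_\lambda=V_\lambda/\max(\abs{V_\lambda},\chi_0)$. Consider the operator $z\mapsto F_{r(z)}\mathbin{\#}N_e(z)$ on $\Hilm\otimes\Alg_O$. Its translate by $g$ is $F_{r(z)}\mathbin{\#}N_g(z)$. The factor $(1-F_{r(z)}^2)^{1/2}$ is compact, norm continuous in $z$, and zero outside $S$. To get a Kasparov cycle, it suffices that $1-\abs{N_e}^2$ and $\abs{N_g-N_e}$ vanish at infinity on $S$, uniformly for $g$ in a compact set.

At points of $S$ with $\nu\ge1$, \eqref{eq:V1} and \eqref{eq:V2} give $\abs{N_e}=1$ and $\abs{N_g-N_e}\le2c(d(g,e)+1)/\nu$. On a $G$-compact set $\{\nu\le R\}$, thinness and \eqref{eq:V3} show that $N_g=N_e=N_\infty$ is a unit vector outside a compact set. So we have a cycle. Let $\alpha$ be its class.

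\emph{Its average.} The class $\Psi(\alpha)$ is represented by $F_{r(z)}\mathbin{\#}\bar N_\lambda(z)$, where $\bar N_\lambda=\int N_x\,d\lambda(x)$. Let $\lambda\in\Conc_n$ and $z\in S$. By Lemma~\ref{lem:conc}(2) and \eqref{eq:V1},
\[
\int\abs{V_x(z)-V_\lambda(z)}\,d\lambda(x)\le cn.
\]
If $\nu(z)\ge cn+1$, it follows from \eqref{eq:V2} that $\abs{N_\lambda(z)}=1$ and $\abs{\bar N_\lambda(z)-N_\lambda(z)}\le2cn/\nu(z)$. If instead $z$ stays in a compact set and $\lambda\to\delta_\infty$, then $\bar N_\lambda(z)$ and $N_\lambda(z)$ both converge uniformly to $N_\infty(z)$, and eventually $\abs{N_\lambda(z)}=1$.

Thus $\abs{\bar N_\lambda-N_\lambda}$ vanishes at infinity on $(\Conc_n\times S)/G$, and $\abs{N_\lambda}=1$ outside a $G$-compact subset of $\Conc_n\times S$. In particular, $\Psi(\alpha)$ is also represented by $F_{r(z)}\mathbin{\#}N_\lambda(z)$.

\emph{Elliptic pairs.} To deform this cycle, consider pairs $(q,W)$. Here $q\colon\Conc\times O\to\Conc$ is an equivariant map and $W_\lambda(z)$ is an equivariant family of vector fields. Both are to be continuous on each $\Conc_n\times O$, with $q$ locally taking values in some $\Conc_m$. Call the pair \emph{elliptic} if the set $\{q\in S_0,\ W=0\}$ is $G$-compact in each $\Conc_n\times O$.

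For an elliptic pair, choose an invariant function $\chi\ge0$ that is positive on this set, such that on each $\Conc_n\times O$ it is continuous and $\{q\in S_0,\ \abs{W}<\chi\}$ is relatively $G$-compact. Such functions exist, even with $G$-compact support on each $\Conc_n\times O$, by Tietze's theorem and induction on $n$. They form a convex set. Hence
\[
F_q\mathbin{\#}\frac{W}{\max(\abs{W},\chi)}
\]
defines a class $[q,W]\in\KC^1_G(B\otimes\Alg_O)$ that does not depend on $\chi$. The quotient only matters where $q\in S_0$, and there it is defined. The class is invariant under elliptic homotopies. We have shown that $\Psi(\alpha)=[r,V]$.

\emph{Deforming $V$.} First shrink $\rho$ to $0$, and then deform $A_z$ linearly to $1$. By \eqref{eq:angle}, the zeros remain the solutions of $z=u_\lambda(z)$. Next replace $\theta$ by $\theta_\tau=(1-\tau)\theta+\tau$ for $\tau\in[0,1]$. This ends at the field $z-v_\lambda$.

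At a zero with $z\in S$ and $\lambda\in\Conc_n$, we have $z=\int\theta_\tau(z,x)v_x\,d\lambda(x)$. So $z\in\Sigma\cap S$ and $k_z^{1/2}h=k_z^{1/2}v_\lambda$. Lemmas~\ref{lem:metric} and~\ref{lem:conc}(2) give
\[
\nu(z)\le\int\abs{k_z^{1/2}(v_\lambda-v_x)}\,d\lambda(x)\le5n.
\]
After a translation, $z$ therefore lies in a fixed compact subset of $O$. Then $\lambda$ stays away from $\delta_\infty$, since otherwise $h$ would tend weakly to $0$. So the homotopy is elliptic.

\emph{Deforming $r$.} Now let $q_\tau=(1-\tau)r(z)+\tau\lambda$. At a zero $z=v_\lambda$ we have $q_\tau\le2(\lambda+\lambda*\kappa)$ by \eqref{eq:r}. Lemma~\ref{lem:conc}(4) shows that this homotopy is elliptic as well. Thus $\Psi(\alpha)=[\lambda,\,z-v_\lambda]$.

\emph{Passing to $\HH$.} Elliptic pairs also make sense over $\HH$, where they give classes in $\KC^1_G(B\otimes\Alg)$. The last pair is defined over $\HH$, and we may take $\chi$ supported over $O$. The operator is then a symmetry modulo the ideal $\Alg_O$, so by excision its class over $\HH$ is $\iota_*\Psi(\alpha)$. Over $\HH$, the pairs $(\lambda,\,z-\tau v_\lambda)$ form an elliptic homotopy. For $\tau=0$ and $\chi=1$ we obtain $F_\lambda\mathbin{\#}\bigl(z/\max(\abs{z},1)\bigr)$. This is the usual formula for the exterior product $b_*(a)$.
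\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:factor}]
Let $B$ be proper. By (A), $1_B\otimes\beta$ is a $\KK^G$-equivalence between proper algebras. By Lemma~\ref{lem:average}, $\Psi$ commutes with $\beta_*$ and $\iota_*$. Proposition~\ref{pro:lift} shows that $\Psi$ is surjective in degree $1$ for $B\otimes\Alg$. Hence it is surjective for $B\otimes\Sus$, as required. For the last assertion, take $B=C_0(G)$ and use (C), Lemma~\ref{lem:sigma}, and the isomorphism $C_0(X\times G)\rtimes G\cong C_0(X)\otimes\mathbb K(L^2G)$.
\end{proof}

\section{Regularising classes and dual Dirac morphisms}

We draw some consequences that need no hypothesis on $G$.

\begin{thm}\label{the:regularising}
The regularising classes are exactly the classes in the range of $\sigma^*\colon\KC^*_G(\C)\to\RKK^G_*(\EG;\C,\C)$.
\end{thm}

\begin{proof}
The morphism $b\circ\Dirac$ is a weak equivalence of degree $1$. By (A), $\iota=b\circ\Dirac\circ\pi$ for some $\pi\in\KK^G_1(\Alg_O,\ADir)$.

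The fields $z-v_{\sigma(y)}$, $y\in\EG$, have their zeros in $O$. As in the last step of the proof of Proposition~\ref{pro:lift}, they define a class in $\RKK^G_1(\EG;\C,\Alg_O)$ that $\iota$ maps to $p_\EG^*(b)$. By (B), this class is a morphism $j\in\KK^G_1(\ADir,\Alg_O)$ with $\iota\circ j=b\circ\Dirac$. Then $\pi\circ j=1$ by (A).

Since $\pi$ is split surjective, $b_*$ maps the regularising classes bijectively onto
\[
\iota_*\,p_\EG^*\,\KK^G_{*+1}(\C,\Alg_O)=\sigma^*\,\iota_*\,\Psi\,\KK^G_{*+1}(\C,\Alg_O).
\]
By Proposition~\ref{pro:lift} for $B=\C$ and $B=\Sus$, the right hand side is $\sigma^*\KC^{*+1}_G(\Alg)=b_*\,\sigma^*\KC^*_G(\C)$. Finally, $b_*$ is injective on $\RKK^G_*(\EG;\C,\C)$ by (A) and (B).
\end{proof}

\begin{cor}\label{cor:cocompact}
The group $G$ has a dual Dirac morphism if and only if every $\Conc_n$ is $G$-compact.
\end{cor}

\begin{proof}
If every $\Conc_n$ is $G$-compact, then $(\C,0)$ is a cycle for $\KC^0_G(\C)$. So $1$ is regularising.

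Conversely, let $1=\sigma^*[\Hilm,F]$. The index of the Fredholm operator $F_\lambda$ is locally constant on each $\Conc_n$. Any two points of $\Conc$ are joined by a segment in some $\Rips_m$. So the index is $1$ everywhere. But $F_\lambda$ is invertible outside a $G$-compact subset of $\Conc_n$.
\end{proof}

\begin{cor}\label{cor:coarse}
Let $G$ and $G'$ be locally compact groups, and suppose that $\abs{G}$ embeds coarsely in $\abs{G'}$. If $G'$ has a dual Dirac morphism, then so has $G$.
\end{cor}

\begin{proof}
Let $f$ be a Borel coarse embedding and let $d'$ be the metric on $G'$. Embed $G'$ isometrically in a Banach space and put $\tilde f(x)=\int f(xg)\kappa(g)\,dg$. This map is uniformly continuous and close to $f$. So $\sup_g\norm{\tilde f(gx)-\tilde f(gy)}$ is a continuous left invariant pseudometric on $G$. Corollary~\ref{cor:cocompact} holds for any choice of $d$, so we may add this pseudometric to $d$. Then $d'(f(x),f(y))\le d(x,y)+\mathrm{const}$.

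For a test function $\phi$ on $G'$, the same smoothing turns $\phi\circ f$ into a uniformly close function to which Lemma~\ref{lem:conc}(2) applies, with a constant independent of $\phi$. Hence $f_*$ maps $\Conc_n(G)$ into some $\Conc_m(G')$, which is $G'$-compact. So each $f_*\lambda$ gives mass at least $1/2$ to a ball of bounded radius. The same then holds for $\lambda$, and $\Conc_n(G)$ is $G$-compact.
\end{proof}

\section{Descent}

We now turn to the main theorem. Let $G_0$ be the identity component of $G$, and let $\bar G=G/G_0$.

\begin{defn}\label{def:dim}
The group $G$ has \emph{finite rational dimension} if the trivial $\bar G$-module $\Q$ has a resolution of finite length by direct summands of direct sums of modules $\Q[\bar G/U]$, with $U\subseteq\bar G$ compact and open.
\end{defn}

These summands are the projective objects among the smooth $\Q\bar G$-modules; see \cite{CW}. For discrete $G$, the condition says that $\operatorname{cd}_\Q G<\infty$. It holds if $G$ acts simplicially with finite stabilisers on a finite dimensional $\Q$-acyclic complex, whatever the finite subgroups are.

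\begin{thm}\label{the:descent}
Let $G$ be a locally compact group of finite rational dimension. The following are equivalent:
\begin{enumerate}[(1)]
\item $G$ has a dual Dirac morphism;
\item $\mu^*_{\abs{G},H,D}$ is an isomorphism for all compact $H\subseteq G$ and all $H$-$C^*$-algebras $D$;
\item $\mu^*_{\abs{G}}$ is an isomorphism;
\item $\mu^*_{\abs{G}}\otimes\Q$ is an isomorphism.
\end{enumerate}
\end{thm}

We first check that this covers the locally compact groups considered in \cite{EM}. The proof of the theorem follows after two lemmas on towers.

\subsection{Groups with a cocompact universal space}

\begin{lemma}
If $\EG$ is $G$-compact, then $G$ has finite rational dimension.
\end{lemma}

\begin{proof}
Fix a compact open subgroup $U\subseteq\bar G$. Let $\Delta$ be the barycentric subdivision of the complex of all finite subsets of $\bar G/U$. Its rational chain complex is a projective resolution of $\Q$. Pushing $\sigma(y)$ forward to $\bar G/U$ gives an equivariant map from $\EG/G_0$ to a finite dimensional subcomplex of $\Delta$.

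Let $L\subseteq G$ be the preimage of a compact open subgroup of $\bar G$. It is almost connected. By \cite{Abels}, $\EG$ is $L$-homotopy equivalent to $L/K$ for a maximal compact subgroup $K$, and $G_0$ is transitive on $L/K$. So the $L$-fixed set in $\EG/G_0$ is contractible. Induction over the cells now gives an equivariant map $\Delta\to\EG/G_0$.

After cellular approximation, the composite $\Delta\to\Delta$ induces a chain map that is homotopic to the identity and vanishes in high degrees. Hence $\Q$ has finite projective dimension.
\end{proof}

\subsection{Towers}

A tower $(A_n)$ of Abelian groups is \emph{pro-zero} if for each $n$ there is $m>n$ such that $A_m\to A_n$ vanishes. Pro-zero towers are closed under subquotients and extensions. The next lemma is a rational variant of a theorem of Brayton Gray \cite{Gray}. It is the reason why we need no coefficients.

\begin{lemma}\label{lem:baire}
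Let $(A_n)$ be a tower of countable Abelian groups. If $\varprojlim A_n$ and $\varprojlim^1A_n$ are torsion groups, then $(A_n\otimes\Q)$ is pro-zero.
\end{lemma}

\begin{proof}
Write $f$ for the maps of the tower. On the Polish group $\Pi=\prod A_n$, let $(\partial x)_j=x_j-f(x_{j+1})$. The kernel and cokernel of $\partial$ are $\varprojlim$ and $\varprojlim^1$. For $k\ge1$, consider the Polish group $\{(x,y)\in\Pi^2:\partial x=ky\}$ and its projection to $y$. The images of these projections cover $\Pi$. So one of them is non-meagre, and for this $k$ the projection is open by the open mapping theorem \cite[Section 1.2]{BK}.

Fix $n$. The image of the open subgroup $\{x_n=0\}$ contains, for some $m>n$, all $y$ supported in position $m$. Given $a\in A_m$, we therefore find $x$ with
\[
x_n=0,\qquad x_m=ka+f(x_{m+1}),\qquad x_j=f(x_{j+1})\quad\text{for $j\ne m$.}
\]
The tail $(x_j)_{j>m}$ defines an element of $\varprojlim A_j$, so $x_{m+1}$ is torsion. Since $f^{m-n}(x_m)=0$, the element $f^{m-n}(a)$ is torsion.
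\end{proof}

Let $\Hc^*$ denote sheaf cohomology with compact supports, with coefficients in $\Q$ unless specified. See \cite{Bredon} for the standard properties used below.

\begin{lemma}\label{lem:quotient}
Let $G$ have finite rational dimension. Let $Y_1\subseteq Y_2\subseteq\dotsb$ be closed equivariant inclusions of locally compact Hausdorff spaces on which $G$ acts freely and properly. If $(\Hc^p(Y_n))_n$ is pro-zero for every $p$, then so is $(\Hc^p(Y_n/G))_n$.
\end{lemma}

\begin{proof}
We first divide by $G_0$. Let $\pi\colon Y_n\to Y_n/G_0$ be the orbit map. By base change, $\pi^*R^q\pi_!\Q$ is the constant sheaf $\Hc^q(G_0)$. Since $\pi$ is an open surjection with connected fibres, $\pi_*\pi^*$ is the identity on sheaves. So $R^q\pi_!\Q$ is itself constant, compatibly with restriction in $n$. The Leray spectral sequences therefore read
\[
E_2^{pq}=\Hc^p(Y_n/G_0)\otimes\Hc^q(G_0)\Longrightarrow\Hc^{p+q}(Y_n).
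\]
As $G_0$ is homeomorphic to the product of a compact group and a Euclidean space, there is a least $q$ with $\Hc^q(G_0)\ne0$. Suppose that $p$ is least such that $(\Hc^p(Y_n/G_0))$ is not pro-zero. No non-zero differential leaves the position $(p,q)$, and the finitely many that arrive there come from pro-zero towers. So $E_\infty^{pq}$ is not pro-zero, contrary to the hypothesis.

We may thus assume that $G=\bar G$ is totally disconnected. Let $\pi\colon Y_n\to Y_n/G$ be the orbit map and $\mathcal F=\pi_!\Q$. The fibres are zero dimensional, so $\Hc^*(Y_n/G;\mathcal F)=\Hc^*(Y_n)$. The sheaf $\mathcal F$ carries a $G$-action, and its stalks are isomorphic to the module $C_c^\infty(G,\Q)$ of locally constant, compactly supported functions.

Choose a right Haar measure for which compact open sets have rational volume. Integration along the orbits gives a surjection from $\mathcal F$ to the constant sheaf $\Q$, which transforms under $G$ by a character $\chi\colon G\to\Q_{>0}$. For a smooth module $P$, let $\mathcal F_P$ be the sheaf of $G$-coinvariants of $P\otimes\chi^{-1}\otimes\mathcal F$. Its stalks are isomorphic to $P$, naturally in $P$. So $P\mapsto\mathcal F_P$ is exact, and $\mathcal F_\Q$ is the constant sheaf. For $P=\Q[G/U]$ we get the $U$-coinvariants of $\mathcal F$. Averaging over $U$ makes them a direct summand of $\mathcal F$.

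Definition~\ref{def:dim} now yields a finite resolution of the constant sheaf on $Y_n/G$ by direct summands of direct sums of copies of $\mathcal F$. It is compatible with restriction in $n$. Since $\Hc^*$ commutes with direct sums, each term has pro-zero cohomology in each degree. The long exact sequences give the same for the constant sheaf.
\end{proof}

\subsection{Proof of the Descent Principle}

\begin{proof}[Proof of Theorem~\ref{the:descent}]
Facts (B) and (C) give (1)$\Rightarrow$(2), and (2)$\Rightarrow$(3)$\Rightarrow$(4) is trivial.

Assume (4). For $B=C_0(G)$, the composite $\sigma^*\circ\Psi$ is then a rational isomorphism. Since $\Psi$ is surjective, $\sigma^*$ is a rational isomorphism. Hence so is \eqref{eq:res}. Form the mapping cones
\[
Z_n=(\Conc_n\times\{0\})\cup(\Rips_n\times[0,1)).
\]
These are second countable, locally compact, proper $G$-spaces, and each is closed in the next. By (E), $\K_*(\varprojlim C_0(Z_n))$ is a torsion group. Thus $\varprojlim$ and $\varprojlim^1$ of the towers of countable groups $\K^*(Z_n)$ are torsion. By Lemma~\ref{lem:baire} and the Chern character, $(\Hc^p(Z_n))$ is pro-zero for all $p$.

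By a theorem of William Veech \cite{Veech}, $G$ acts freely on some non-empty compact Hausdorff space $\Omega$. Write $X'=(X\times\Omega)/G$ for a proper $G$-space $X$. By the K\"unneth formula, Lemma~\ref{lem:quotient} applies to $Y_n=Z_n\times\Omega$. So the outer terms of the exact sequences
\[
\Hc^0(Z_n')\to\Hc^0(\Conc_n')\to\Hc^0(\Rips_n')\to\Hc^1(Z_n')
\]
form pro-zero towers. Consequently, $\varprojlim\Hc^0(\Conc_n')\cong\varprojlim\Hc^0(\Rips_n')$.

The spaces $\Rips_n'$ are compact, so the constant function $1$ belongs to the right hand side. It lifts to a compatible family of compactly supported, locally constant functions $f_n$ on $\Conc_n'$. Every point of $\Conc_n'$ lies in some $\Rips_m'$ with $m\ge n$, and there $f_n=f_m=1$. Hence $\Conc_n'$ is compact, and so is $\Conc_n/G$. Corollary~\ref{cor:cocompact} gives (1).
\end{proof}

\section{Two limits to descent}

We show that neither the dimension hypothesis nor injectivity can be omitted from Theorem~\ref{the:descent}. Damian Osajda \cite{Osajda}, using an embedding theorem of Mark Sapir \cite{Sapir}, constructed a discrete group $\Gamma$ with finite $B\Gamma$ that contains a coarsely embedded expander. We fix such a group.

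Push the uniform measures on the expander graphs forward to $\Gamma$. By the Poincar\'e inequality, the resulting measures all lie in one $\Conc_n$. The largest mass that they give to a ball of fixed radius tends to zero. By Corollaries~\ref{cor:cocompact} and~\ref{cor:coarse}, no discrete group containing $\Gamma$ has a dual Dirac morphism.

\subsection{Infinite dimensional classifying spaces}

Thompson's group $\Thom$ is torsion free and of type $F_\infty$, and $\mathrm H^*(\Thom;\Z\Thom)=0$ by \cite{BG}. It has the Haagerup property by \cite{Farley}.

\begin{thm}\label{the:infinite}
The group $G=\Gamma\times\Thom$ is torsion free, is of type $F_\infty$, and has no dual Dirac morphism. For every $C^*$-algebra $D$, the coarse co-assembly map of $G$ with coefficients $D$ is an isomorphism; in fact, its source and target vanish.
\end{thm}

\begin{proof}
Only the vanishing remains to be shown. By \cite{HK}, the Dirac morphism of $\Thom$ is invertible. So $\C$ lies in the localising subcategory of $\KK^\Thom$ generated by $C_0(\Thom)$; see \cite[Section 8 and Proposition 9.2]{MN}. It also follows that a Dirac morphism $\ADir_\Gamma\to\C$ for $\Gamma$, with trivial action of $\Thom$, is one for $G$.

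Let $B=C_0(\Gamma,D)$, and let $A$ be $\C$ or $\ADir_\Gamma$. By (B) and (C), we must show that the cohomological functor
\[
h(X)=\KK^G_*\bigl(A\otimes X,\,B\otimes C_0(\Thom)\bigr),\qquad X\in\KK^\Thom,
\]
vanishes on $\C$. This functor turns direct sums into products.

Choose a resolution $L_\bullet\to\Z$ by finitely generated free $\Z\Thom$-modules. Since $\KK^\Thom(C_0(\Thom),X)=\K_0(X)$, it is the $\K$-theory of a complex $X_\bullet\to\C$ whose terms are finite sums of copies of $C_0(\Thom)$. The adjunction between induction and restriction for $\Gamma\subseteq G$ gives
\[
h(C_0(\Thom))=\KK^\Gamma_*\bigl(A,B\otimes C_0(\Thom)\bigr),
\]
where $\Z\Thom$ acts by translations on the last tensor factor.

Thus $h(X_\bullet)$ is obtained by applying the additive functor $\KK^\Gamma_*(A,B\otimes-)$ to a cochain complex in $\KK$. Its terms are countable direct sums of copies of $\C$, and its $\K$-theory is $\Hom_{\Z\Thom}(L_\bullet,\Z\Thom)$. This is an acyclic complex of free Abelian groups, so it is contractible. On such direct sums $\K_0$ is fully faithful. Hence the complex is contractible in $\KK$, and $h(X_\bullet)$ is exact in all degrees.

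By \cite[Section 3]{Meyer}, $\C$ is the homotopy colimit of a sequence $0=P_{-1}\to P_0\to P_1\to\dotsb$, where the cone of $P_{k-1}\to P_k$ is $X_k[k]$ and the connecting maps give the differentials of $X_\bullet$. Suppose inductively that $h(P_k)\to h(P_{k-1})$ vanishes. Then every element of $h(P_k)$ comes from $h(X_k[k])$. If it extends to $P_{k+1}$, it comes from a cocycle. This cocycle is a coboundary, so the element is zero. Hence all maps $h(P_{k+1})\to h(P_k)$ vanish, and the Milnor sequence gives $h(\C)=0$.
\end{proof}

\subsection{Surjective co-assembly maps}

The second example uses a separating hypersurface, in the spirit of John Roe's partitioned manifold index theorem \cite{Roe}.

\begin{thm}\label{the:surjective}
There is a closed aspherical manifold whose fundamental group $G$ has no dual Dirac morphism, although $\mu^*_{\abs{G}}$ is surjective. For this group, $\mu^*_{\abs{G}}$ is not rationally injective.
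\end{thm}

\begin{proof}
Thicken $B\Gamma$ to a compact PL manifold, choose a flag PL triangulation of its boundary, and apply the reflection group trick of Michael Davis \cite[Chapter 11]{Davis}. This gives a contractible manifold $X$ with a proper cocompact action of a group $\tilde W\rtimes\Gamma$, where $\tilde W$ is a right-angled Coxeter group. This group has a torsion free subgroup $G\supseteq\Gamma$ of finite index. So $X/G$ is a closed aspherical manifold, and $G$ has no dual Dirac morphism.

The wall $Y\subseteq X$ of a generating reflection is a contractible, bicollared hypersurface that separates $X$. It is the Davis complex of the finitely generated Coxeter group $W'$ of the link of the corresponding vertex. The group $\Lambda=G\cap W'$ acts freely and cocompactly on $Y$ and preserves its sides. It has the Haagerup property \cite{BJS}, and hence a dual Dirac morphism \cite{HK}.

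Choose a $\Lambda$-invariant collar $Y\times[-1,1]$. Let $f\colon X\to[-1,1]$ be the collar coordinate, extended by $\pm1$. For a $\Lambda$-$C^*$-algebra $B$, suspension and the inclusion of the open collar give a map
\[
i_B\colon\K_*(C_0(Y,B)\rtimes\Lambda)\to\K_{*+1}(C_0(X,B)\rtimes\Lambda),
\]
which is natural for $B\in\KK^\Lambda$. By (D) and Green's Imprimitivity Theorem, its source is $\RKK^\Lambda_*(Y;\C,B)$ and its target is $\RKK^G_{*+1}(X;\C,\Ind_\Lambda^GB)$.

For $y\in X$, define a bounded function on $G/\Lambda$ by $F_y(g\Lambda)=f(g^{-1}y)$. A compact subset of $X$ meets only finitely many translates of the collar. Since $X$ is path connected, $1-F_y^2$ and $F_y-F_{y'}$ therefore have finite support. Moreover, $gF_y=F_{gy}$. So any $F_y$ defines a class $\xi\in\KK^G_1(\C,C_0(G/\Lambda))$, and $p_X^*\xi$ is represented by the equivariant family $(F_y)$. Under the identification above, this is the class of $f$, namely $i_\C(1)$.

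By naturality, each $\alpha\in\KK^\Lambda_*(\C,C_0(\Lambda))$ satisfies
\[
p_X^*\bigl(\Ind_\Lambda^G(\alpha)\circ\xi\bigr)=\pm\,i_{C_0(\Lambda)}(p_Y^*\alpha).
\]
Here $p_Y^*$ is surjective by (B). The map $i_{C_0(\Lambda)}$ is the map $\K^*(Y)\to\K^{*+1}(X)$ on compactly supported $\K$-theory. By Poincar\'e duality both groups are infinite cyclic, generated by the Bott classes of open balls, so it is an isomorphism. Hence $p_X^*$ is surjective for the coefficient algebra $\Ind_\Lambda^GC_0(\Lambda)=C_0(G)$. By (C), $\mu^*_{\abs{G}}$ is surjective. The last assertion now follows from Theorem~\ref{the:descent}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Abels} H. Abels, \emph{Parallelizability of proper actions, global $K$-slices and maximal compact subgroups}, Math. Ann. 212 (1974), 1--19.

\bibitem{BK} H. Becker and A. S. Kechris, \emph{The descriptive set theory of Polish group actions}, Cambridge University Press, 1996.

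\bibitem{BJS} M. Bo\.zejko, T. Januszkiewicz and R. J. Spatzier, \emph{Infinite Coxeter groups do not have Kazhdan's property}, J. Operator Theory 19 (1988), 63--67.

\bibitem{Bredon} G. E. Bredon, \emph{Sheaf theory}, second edition, Springer, 1997.

\bibitem{BG} K. S. Brown and R. Geoghegan, \emph{An infinite-dimensional torsion-free $FP_\infty$ group}, Invent. Math. 77 (1984), 367--381.

\bibitem{CW} I. Castellano and T. Weigel, \emph{Rational discrete cohomology for totally disconnected locally compact groups}, J. Algebra 453 (2016), 101--159.

\bibitem{CGM} A. Connes, M. Gromov and H. Moscovici, \emph{Group cohomology with Lipschitz control and higher signatures}, Geom. Funct. Anal. 3 (1993), 1--78.

\bibitem{Davis} M. W. Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.

\bibitem{EM} H. Emerson and R. Meyer, \emph{A descent principle for the Dirac dual Dirac method}, Topology 46 (2007), 185--209. Statement numbers refer to the preprint of May 2004, arXiv:math/0405388.

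\bibitem{EM2} H. Emerson and R. Meyer, \emph{Dualizing the coarse assembly map}, J. Inst. Math. Jussieu 5 (2006), 161--186.

\bibitem{EW} A. Engel and C. Wulff, \emph{Coronas for properly combable spaces}, arXiv:1711.06836.

\bibitem{Farley} D. S. Farley, \emph{Proper isometric actions of Thompson's groups on Hilbert space}, Int. Math. Res. Not. 2003, 2409--2414.

\bibitem{Gray} B. I. Gray, \emph{Spaces of the same $n$-type, for all $n$}, Topology 5 (1966), 241--243.

\bibitem{Gromov} M. Gromov, \emph{Metric structures for Riemannian and non-Riemannian spaces}, Birkh\"auser, 1999.

\bibitem{HK} N. Higson and G. Kasparov, \emph{$E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space}, Invent. Math. 144 (2001), 23--74.

\bibitem{HKT} N. Higson, G. Kasparov and J. Trout, \emph{A Bott periodicity theorem for infinite dimensional Euclidean space}, Adv. Math. 135 (1998), 1--40.

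\bibitem{Kasparov} G. Kasparov, \emph{Equivariant $KK$-theory and the Novikov conjecture}, Invent. Math. 91 (1988), 147--201.

\bibitem{KS} G. Kasparov and G. Skandalis, \emph{Groups acting properly on ``bolic'' spaces and the Novikov conjecture}, Ann. of Math. 158 (2003), 165--206.

\bibitem{Meyer} R. Meyer, \emph{Homological algebra in bivariant $K$-theory and other triangulated categories. II}, Tbil. Math. J. 1 (2008), 165--210.

\bibitem{MN} R. Meyer and R. Nest, \emph{The Baum-Connes conjecture via localisation of categories}, Topology 45 (2006), 209--259.

\bibitem{OpenAI} OpenAI, \emph{A torsion-free counterexample to reduced Baum--Connes injectivity}, preprint, September 2026, github.com/openai/math.

\bibitem{Osajda} D. Osajda, \emph{Small cancellation labellings of some infinite graphs and applications}, Acta Math. 225 (2020), 159--191.

\bibitem{Phillips} N. C. Phillips, \emph{Representable $K$-theory for $\sigma$-$C^*$-algebras}, $K$-Theory 3 (1989), 441--478.

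\bibitem{Roe} J. Roe, \emph{Partitioning noncompact manifolds and the dual Toeplitz problem}, in: Operator algebras and applications, Vol.~1, Cambridge University Press, 1988, 187--228.

\bibitem{Sapir} M. Sapir, \emph{A Higman embedding preserving asphericity}, J. Amer. Math. Soc. 27 (2014), 1--42.

\bibitem{Tessera} R. Tessera, \emph{Coarse embeddings into a Hilbert space, Haagerup property and Poincar\'e inequalities}, J. Topol. Anal. 1 (2009), 87--100.

\bibitem{Tu} J.-L. Tu, \emph{The gamma element for groups which admit a uniform embedding into Hilbert space}, Oper. Theory Adv. Appl. 153, Birkh\"auser, 271--286.

\bibitem{Veech} W. A. Veech, \emph{Topological dynamics}, Bull. Amer. Math. Soc. 83 (1977), 775--830.

\end{thebibliography}

\end{document}
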